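\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm,mathtools,bm}
\usepackage{hyperref}

\newcommand{\tp}[1]{\prescript{t}{}{#1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Long-time Strichartz estimates on generic tori\\ in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deng, Germain, Guth and Rydin Myerson conjectured optimal $L^p$ bounds, over arbitrarily long times, for the Schr\"odinger equation on a generic flat torus, and proved them in dimension two for $p\geq 8$. We prove their conjecture in every dimension $d$ for all even $p\geq C$ and all real $p\geq\min(C\sqrt d,4d+2)$, where $C$ is an absolute constant. The conjecture remains open for small exponents.
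\end{abstract}

\section{Introduction}

For $N\geq1$, a positive definite symmetric $d\times d$ matrix $Q$ with $d\geq 2$, and complex coefficients $a_{\bm m}$ with $\sum|a_{\bm m}|^2=1$, let
\begin{equation}\label{eq:u}
u(t,\bm x)=\sum_{\bm m\in\Z^d,\ |\bm m|\leq N}a_{\bm m}\,\e\big(t\,\bm mQ\tp{\bm m}+\bm m\tp{\bm x}\big),
\end{equation}
where $\e(z)=\e^{2\pi\mathrm iz}$ and $\bm x\in\T^d=\R^d/\Z^d$. Up to a linear change of variables, these are the normalized solutions with frequencies at most $N$ of the Schr\"odinger equation on an arbitrary flat torus. Given $p\geq2$, we put
\begin{equation}\label{eq:sigma}
r=\frac p2-1,\qquad \sigma=\max_{n\in\{0,\dots,d\}}n(r-n-1).
\end{equation}
Bourgain and Demeter \cite{BD} proved that the integral of $|u|^p$ over $[0,1]\times\T^d$ is $O(N^\epsilon(N^{dr-2}+1))$. Over longer times the answer depends on the arithmetic of $Q$. Deng, Germain, Guth and Rydin Myerson \cite[conjecture 1.1]{DGGM} conjectured that for almost every $Q$ and all $N,T\geq1$,
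\begin{equation}\label{eq:conj}
\int_0^T\!\!\int_{\T^d}|u(t,\bm x)|^p\dd\bm x\dd t\ll_{Q,p,\epsilon}N^\epsilon\big(N^{dr-2}+TN^\sigma\big).
\end{equation}
For $p\leq2+4/d$ this follows from \cite{BD}. Beyond that range they obtained the following.

\begin{theorem}[\cite{DGGM}]\label{thm:old}
If $d=2$ and $p\geq8$, then \eqref{eq:conj} holds for almost every $Q$.
\end{theorem}

The examples in \cite{DGGM} show that both terms in \eqref{eq:conj} are needed, for every $Q$. Indeed, take constant coefficients on an $n$-dimensional coordinate cube. For $n=d$, the times $t\ll N^{-2}$ give the first term. For any $n$, the pigeonhole principle provides a set of times of measure $\gg TN^{-n(n+1)}$ at which all $tQ_{ij}$ with $i,j\leq n$ are within a small multiple of $N^{-2}$ of integers, and these contribute $\gg TN^{n(r-n-1)}$.

The extension of theorem \ref{thm:old} to $d>2$ is posed as a problem in \cite[section 1.4]{DGGM}. To our knowledge, \eqref{eq:conj} has not been established for any $d\geq3$ and $p>2+4/d$. Generic \emph{rectangular} tori obey a different bound, proved for $p\geq6$ by Deng, Germain and Guth \cite{DGG}. For non-rectangular Diophantine tori of dimension four, Yang \cite{Yang} recently showed that for $p>3$ the unit-time bound persists up to some positive power of $N$. Our result gives the optimal power in every dimension. Here $\{\cdot\}$ denotes the fractional part.

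\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $d\geq2$ and suppose that
\begin{equation}\label{eq:range}
p\geq4d+2\qquad\text{or}\qquad p\geq C\sqrt{1+d\,\{p/2\}}.
\end{equation}
Then for Lebesgue almost every positive definite $Q$, the bound \eqref{eq:conj} holds for all $\epsilon>0$, uniformly in $N,T\geq1$ and the coefficients $a_{\bm m}$.
\end{theorem}

For example, if $d=3$ and $p\geq14$, the unit-time bound persists up to $T=N^{10}$, compared with $T=N^4$ on generic rectangular tori. For even $p$ the threshold does not depend on the dimension, so the theorem includes all but boundedly many of the $d$ exponents $p=4n+2$ at which the extremal example changes. For large $d$ it contains the range $p\geq2d+4$ corresponding to theorem \ref{thm:old}. We do not prove the whole conjecture: our constant $C$ is large, we have not computed it, and exponents such as $p=6$ remain open.

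In section \ref{sec:gram} we reduce the theorem to a question about the numbers $\operatorname{tr}(QG)$, where $G$ runs over integral Gram matrices counted with multiplicity: how many can lie in one interval of length $1/T$? The reduction uses the decoupling theorem of Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ}. In section \ref{sec:rep} we bound the multiplicities by means of Siegel's formula, a tool suggested for this purpose in \cite{DGGM}, and show that matrices of nearly maximal multiplicity almost surely do not cluster.

The remaining matrices are treated in section \ref{sec:proof}. The main step is proposition \ref{prop:light}, which controls all intervals at once through a moment of order about $d/r$. In general this moment cannot simply be averaged over $Q$, since nearly rational forms may dominate the average. We therefore split it in two. The first part has few terms and is estimated by an almost sure bound for theta sums. The variance of the second part involves only tuples of Gram matrices with many linear relations, and these are rare. A separate argument is needed when $p$ is close to $4d+2$, see section \ref{sec:top}.

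\section{Mean values and Gram matrices}\label{sec:gram}

Until section \ref{sec:end} we assume $4\leq r\leq2d$. We set
\begin{equation}
D=\tfrac12d(d+1),\qquad\rho=dr-\sigma,\qquad\beta=2D-\rho,\qquad T=N^{\rho-2}.
\end{equation}
Since $\frac14r^2-\frac12r\leq\sigma\leq\frac14r^2$, we have
\begin{equation}\label{eq:rho}
\rho\geq dr-\tfrac14r^2\geq\tfrac12dr,\qquad\beta\geq(d-\tfrac12r)^2.
\end{equation}
For this $T$ the two terms in \eqref{eq:conj} agree. A time translate of \eqref{eq:u} has the same form, so \eqref{eq:conj} for this $T$ implies it for all others.

We restrict $N$ to powers of $2$ and $Q$ to a fixed compact set $\cQ$ of positive definite matrices. \emph{Almost surely} means for almost every $Q\in\cQ$ and all sufficiently large $N$. By the Borel--Cantelli lemma, a statement holds almost surely if it fails on a set of measure $O(N^{-\epsilon})$. We write $U\preceq V$ if $U\ll_\epsilon N^\epsilon V$ for every $\epsilon>0$. Multiplicative constants may depend on $d$, $p$, $\cQ$ and, in almost sure statements, on $Q$. Constants implied by $O(\cdot)$ in an exponent of $N$ are absolute.

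\subsection{Reduction to a counting problem}

For a finite set $\cA\subset\Z^d$, let $\mathcal E_s(\cA)$ be the number of pairs of $s$-tuples from $\cA$ having the same values of $\sum\bm m_i$ and of the matrix $\sum\tp{\bm m}_i\bm m_i$.

\begin{lemma}\label{lem:energy}
Let $\nu\geq1$ be an integer, $0\leq\tau\leq\nu$, and let $\cA\subset\Z^d$ consist of vectors of length $O(N)$. Then
\begin{equation}
\mathcal E_{\nu+1}(\cA)\preceq(\#\cA)^{\nu+1-\tau}\Big(N^{d\tau}+\max_{0\leq n\leq d}N^{n(\nu+\tau-n-1)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Theorem 1.1 of \cite{GOZZ}, applied to the $D$ quadratic monomials and stated in its usual form for exponential sums, says that for $2\leq q\leq P$,
\[
\Big\|\sum_{|\bm m|\ll N}b_{\bm m}\e(\bm mX\tp{\bm m}+\bm m\tp{\bm x})\Big\|_{L^P(\T^D\times\T^d)}\preceq N^\Gamma\|b\|_{\ell^q},
\]
where
\[
\Gamma=\max_{0\leq n\leq d}\ \max_{0\leq D'\leq D}\Big(n\big(1-\tfrac1P-\tfrac1q\big)-l\big(\tfrac12-\tfrac1P\big)-\tfrac{2(D-D')}P\Big).
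\]
Here $l=l(n,D')\leq n$ is the least number of variables on which $D'$ linearly independent quadratic forms can jointly depend after restriction to an $n$-dimensional subspace. The forms whose restrictions depend on $l$ given variables make up a space of codimension $\frac12n(n+1)-\frac12l(l+1)$, so $2(D-D')\geq n(n+1)-l(l+1)$. With $P=2\nu+2$ and $P/q=\nu+1-\tau$ we obtain
\[
P\Gamma\leq\max_{0\leq l\leq n\leq d}\big(n(\nu+\tau-n-1)-l(\nu-l-1)\big).
\]
This is convex in $l$, and equals $n\tau$ at $l=n$. The lemma follows on taking for $b$ the indicator function of $\cA$.
\end{proof}

We now write $r=\nu+\tau$, where the integer $\nu$ will be chosen later subject to
\begin{equation}\label{eq:tau}
0\leq\tau\leq\nu,\qquad d\tau\leq\sigma,
\end{equation}
and put $s=\nu+1$. To a tuple $(\bm m_0,\dots,\bm m_\nu)$ we attach $\bm\xi=\sum\bm m_i$ and the $\nu\times d$ matrix $K$ with rows $\bm y_j=\bm m_0+\dots+\bm m_{j-1}-j\bm m_j$. The tuple is determined by $(\bm\xi,K)$, and also by $(\bm m_0,K)$. The vectors
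\[
\bm v_j=\tfrac1{j(j+1)}(\underbrace{1,\dots,1}_j,-j,0,\dots,0)\in\mathbb Q^s,\qquad1\leq j\leq\nu,
\]
are orthogonal to each other and to $(1,\dots,1)$. This gives
\begin{equation}\label{eq:helmert}
\sum_{i=0}^\nu\tp{\bm m}_i\bm m_i=\frac{\tp{\bm\xi}\bm\xi}s+\sum_{j=1}^\nu\frac{\tp{\bm y}_j\bm y_j}{j(j+1)}.
\end{equation}
Let $R\geq s$ be a multiple of $8$ and view the $\bm v_j$ in $\mathbb Q^R$. If $s$ is an odd square we also allow $R=\nu$: in that case $8\mid\nu$, and a rational reflection carries $(1,\dots,1)$ to a coordinate axis and hence the $\bm v_j$ into $\mathbb Q^\nu$. We fix a positive integer $c_0$ such that the $c_0\bm v_j$ lie in the even unimodular lattice $E=E_8^{R/8}\subset\mathbb Q^R$. Their Gram matrix $A$ is diagonal, with entries $A_j=c_0^2/(j(j+1))$.

Let $\cK$ be the set of $K\in\Z^{\nu\times d}$ with entries at most $2\nu N$ in absolute value, and define
\begin{equation}
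w(G)=\#\{K\in\cK:\tp KAK=G\},\qquad\cG=\{G:w(G)>0\}.
\end{equation}
We write $w(\cC)=\sum_{G\in\cC}w(G)$ and $\langle Q,G\rangle=\operatorname{tr}(QG)$. A \emph{window} is a set
\[
W=\{G\in\cG:|\langle Q,G\rangle-b|\leq T^{-1}\},\qquad b\in\R.
\]

\begin{proposition}\label{prop:criterion}
Assume \eqref{eq:tau}. Suppose that, for a given $Q$ and all large $N$, the set $\cG$ can be partitioned into $O(\log^2N)$ classes $\cC$, each satisfying one of the bounds
\begin{align}
\max_W\#(\cC\cap W)&\preceq1,\label{eq:A}\\
w(\cC)^{\tau/\nu}\max_Ww(\cC\cap W)&\preceq N^\sigma,\label{eq:B}
\end{align}
uniformly in $\cC$. Then \eqref{eq:conj} holds for $Q$.
\end{proposition}

\begin{proof}
The coefficients with $|a_{\bm m}|\leq N^{-d}$ contribute $O(1)$ to $u$. Splitting the others dyadically by size, we may assume that they are supported on a set $\cA$ with $M$ elements and are $O(M^{-1/2})$. Then $|u|^p\ll M^\tau|u|^{2s}$.

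Fix an even Schwartz function $\psi\geq0$ with $\psi\geq1$ on $[-1,1]$ and $\hat\psi$ supported in $[-1,1]$. Let $Z(\bm\xi,G)$ count the tuples in $\cA^s$ with sum $\bm\xi$ and $\tp KAK=G$. When $|u|^{2s}$ is expanded and integrated against $\psi(t/T)$, \eqref{eq:helmert} shows that a pair of tuples survives only if $\bm\xi=\bm\xi'$ and $|\langle Q,G-G'\rangle|\leq c_0^2/T$. By the Cauchy--Schwarz inequality,
\[
\frac1T\int_0^T\!\!\int_{\T^d}|u|^p\preceq M^{\tau-s}\max_\cC\sum_{\bm\xi}\sum_W\Big(\sum_{G\in\cC\cap W}Z(\bm\xi,G)\Big)^2,
\]
where $W$ runs over the windows with $b\in T^{-1}\Z$. Under \eqref{eq:A} the term for $\cC$ is $\preceq M^{\tau-s}\mathcal E_s(\cA)$, which is $\preceq N^\sigma$ by lemma \ref{lem:energy} and \eqref{eq:tau}.

Under \eqref{eq:B} we bound one factor of the square by $w(\cC\cap W)$. What is left is at most a constant times the number of tuples with $G\in\cC$, which is at most $\min(M^s,Mw(\cC))$. Since $\min(M^\tau,M^{\tau-\nu}w(\cC))\leq w(\cC)^{\tau/\nu}$, the term is again $\preceq N^\sigma$.
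\end{proof}

\subsection{Points in a window}

If $X_1,\dots,X_k$ are linearly independent integral symmetric matrices, then
\begin{equation}\label{eq:prob}
\operatorname{meas}\{Q\in\cQ:|\langle Q,X_i\rangle|\leq2/T\text{ for all }i\}\ll\frac{T^{-k}}{|X_1\wedge\dots\wedge X_k|}\ll T^{-k}.
\end{equation}
We will also use that an affine subspace of dimension $l$ has $O(\varrho^l)$ integer points in any ball of radius $\varrho\geq1$, uniformly in the subspace.

\begin{lemma}\label{lem:spacing}
Almost surely, every window has $\preceq N^\beta$ elements, and $\preceq N^{k\beta/(D-1)}$ of them lie in any one affine subspace of dimension $k$.
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma, almost every $Q$ satisfies $|\langle Q,X\rangle|\gg_\epsilon|X|^{1-D-\epsilon}$ for all integral symmetric $X\neq0$. Distinct elements of a window are therefore at distance $\succeq T^{1/(D-1)}=N^{2-\beta/(D-1)}$. They lie in a ball of radius $O(N^2)$ and within $O(1)$ of a hyperplane, so both bounds follow by packing.
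\end{proof}

\begin{lemma}\label{lem:pairs}
Let $n\leq d$ and $n'=\max(0,2n-d)$. Suppose that the matrices in $\cC\subset\cG$ have rank at most $n$ and have $\preceq N^x$ different row spaces. Then the set of $Q\in\cQ$ for which some window contains two elements of $\cC$ has measure
\begin{equation}
\preceq N^{2x+2n(n+1)-n'(n'+1)-\rho}.
\end{equation}
\end{lemma}

\begin{proof}
Enlarge each row space to a space $V$ of dimension $n$, and let $\operatorname{Sym}^2V$ be the space of symmetric matrices with rows in $V$. A difference of two elements of $\cC$ lies in one of $\preceq N^{2x}$ spaces $\operatorname{Sym}^2V+\operatorname{Sym}^2V'$. As $\dim V\cap V'\geq n'$, such a space has dimension at most $l=n(n+1)-\frac12n'(n'+1)$. The sum of $(T|X|)^{-1}$ over its nonzero integer points with $|X|\ll N^2$ is $\preceq N^{2l-\rho}$, and we apply \eqref{eq:prob}.
\end{proof}

\section{Representation numbers}\label{sec:rep}

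Let $G\in\cG$ have rank $n\geq1$, so that $n\leq\min(\nu,d)$. Let $\Lambda$ be the lattice of all integer vectors in its row space, and $\Delta=N^\delta\geq1$ its covolume. For each $\Lambda$ we fix a reduced basis, with lengths $\lambda_1,\dots,\lambda_n$, and let $B$ be the $n\times d$ matrix with these rows. Then $\prod\lambda_i\asymp\Delta$, and counting bases shows that there are $\preceq\Delta^d$ lattices of covolume at most $\Delta$.

If $K\in\cK$ and $\tp KAK=G$, the rows of $K$ lie in $\Lambda$ and span its ambient space. Hence $\lambda_i\ll N$ and $K=K'B$, where $K'$ is integral and its $i$th column is $O(N/\lambda_i)$. Thus $G=\tp BSB$, where $S=\tp K'AK'$ is even, positive definite, and determined by $G$. The product of the nonzero eigenvalues of $G$ is $\Delta^2\det S$, so
\begin{equation}\label{eq:S}
\det S\ll(N^n/\Delta)^2,\qquad S_{ij}\ll\frac{N^2}{\lambda_i\lambda_j},\qquad\prod_{i\leq j}\frac{N^2}{\lambda_i\lambda_j}\asymp(N^n/\Delta)^{n+1}.
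\end{equation}
By the choice of $A$, the multiplicity $w(G)$ is at most the number of $n$-tuples in $E$ with Gram matrix $S$.

For a positive integer $c$, let $I_c(S)$ be the order of the subgroup of $(\Z/c\Z)^n$ generated by the rows of $S$. By duality, the number of subgroups of order at most $Y$ is at most the number of sublattices of $\Z^n$ of index at most $Y$, which is $O(Y^n)$. Choosing the subgroup and then the rows, we find
\begin{equation}\label{eq:residues}
\#\{S\bmod c:I_c(S)\leq Y\}\ll Y^{2n}.
\end{equation}

\subsection{Local densities}

The next proposition says that $w(G)$ can exceed its expected size only if $S$ has small image modulo a large integer.

\begin{proposition}\label{prop:local}
Suppose that $\kappa=R-n-1\geq9$. Then there is a finite list, possibly empty or with repetitions, of pairs $(\ell,k)$ with $\ell$ prime and $\kappa-1\leq k\leq n$, such that
\begin{equation}\label{eq:local}
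\prod\ell^{k-4}\leq\det S,\qquad w(G)\preceq(\det S)^{\kappa/2}\prod\ell^{(k-\kappa)^2/8+3k}.
\end{equation}
Moreover, for any real $k_0$ the integer $c=\prod_{k\geq k_0}\ell$ satisfies
\begin{equation}\label{eq:image}
I_c(S)\leq c^{\,n-k_0+4}.
\end{equation}
\end{proposition}

\begin{proof}
We work with $\Z_\ell$-lattices $L$ carrying a nondegenerate $\Z_\ell$-valued quadratic form $\mathsf q$, and take Gram matrices with respect to $(x,y)=\mathsf q(x+y)-\mathsf q(x)-\mathsf q(y)$. We write $L(a)$ for $L$ with the form $a\mathsf q$, and $H$ for the hyperbolic plane, so that $E\otimes\Z_\ell\cong H^{R/2}$. If $L$ has rank $k\equiv n\bmod2$, define $h$ by $2h=k+\kappa+1$. Let $\alpha(L)$ be the local density of representations of $L$ by $H^h$, that is, the limit as $a\to\infty$ of
\[
\ell^{-a(2hk-k(k+1)/2)}\,\#\{\text{linear maps }L/\ell^aL\to H^h/\ell^aH^h\text{ preserving }\mathsf q\bmod\ell^a\}.
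\]
Let $L_\ell$ be the lattice with Gram matrix $S$. Siegel's theorem \cite{Siegel} evaluates a positively weighted average of the representation numbers of $S$ over the genus of $E$. Keeping only the term of $E$ gives
\begin{equation}\label{eq:siegel}
w(G)\ll(\det S)^{\kappa/2}\prod_\ell\alpha(L_\ell).
\end{equation}
We need four standard facts, see \cite[chapter 5]{Kitaoka} and \cite{Maass}.
\begin{enumerate}
\item If $L$ is unimodular, then $\alpha(L)\leq1+O(\ell^{-2})$.
\item If $h>k+1$, that is $k<\kappa-1$, then $\alpha(L)\ll1$ uniformly in $L$ and $\ell$. This is the range of absolute convergence of the Siegel series.
\item We have $\alpha(H\perp L)\leq2\alpha(L)$, by cancellation of hyperbolic planes.
\item If $L'\subset L$ has finite index, then $\alpha(L)\leq[L:L']^\kappa\alpha(L')$. This follows from the expression of $\alpha$ as a sum of primitive densities over superlattices.
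\end{enumerate}
To these we add
\begin{equation}\label{eq:scale}
\alpha(L(\ell))\leq5\,\ell^{(k-\kappa)^2/8}\alpha(L).
\end{equation}
Indeed, modulo $\ell$ the image of a representation of $L(\ell)$ lies in one of the $\prod_{i=0}^{h-1}(1+\ell^i)\leq5\ell^{h(h-1)/2}$ maximal subspaces on which $\mathsf q$ vanishes. The preimage in $H^h$ of such a subspace has index $\ell^h$ and is isometric to $H^h(\ell)$. The maps into it therefore contribute $\ell^{-kh}\ell^{k(k+1)/2}\alpha(L)$ to the density. The total exponent of $\ell$ is $\frac12(k-h)(k-h+1)=\frac18((k-\kappa)^2-1)$, which proves \eqref{eq:scale}.

Now fix $\ell\mid\det S$ and put $L^{(0)}=L_\ell$. At step $i\geq1$ write $L^{(i-1)}=H^{t_i}\perp M_i$, where $M_i$ has no hyperbolic summand, and let $k_i$ be the rank of $M_i$. If $k_i<\kappa-1$ we stop. Otherwise we add $(\ell,k_i)$ to the list and continue as follows. By Hensel's lemma, every zero of $\mathsf q$ on $M_i/\ell M_i$ lies in the radical of the bilinear form, since otherwise $M_i$ would split off $H$. The zeros therefore form a subspace, whose codimension is at most $2$ by the Chevalley--Warning theorem. Let $M_i'\subset M_i$ be its preimage, and put $L^{(i)}=M_i'(\ell^{-1})$.

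This step lowers the valuation of the determinant by at least $k_i-4\geq4$. So the process terminates, and the first bound in \eqref{eq:local} holds. By the fourth fact, \eqref{eq:scale} and $2\kappa+3\leq3k_i$,
\[
\alpha(M_i)\leq5\,\ell^{2\kappa+(k_i-\kappa)^2/8}\alpha(L^{(i)})\leq\ell^{3k_i+(k_i-\kappa)^2/8}\alpha(L^{(i)}).
\]
The hyperbolic summands cost at most $2^n$ altogether, and the last $M_i$ has bounded density. A bounded factor for each prime dividing $\det S$ amounts to $\preceq1$, so \eqref{eq:siegel} gives the second bound in \eqref{eq:local}.

Finally, $k_1\geq k_2\geq\cdots$, and after $i$ completed steps $L_\ell$ has a sublattice of index at most $\ell^{2i}$ with $L^{(i)}(\ell^i)$ as an orthogonal summand. Its Gram matrix $S'$ satisfies $I_{\ell^i}(S')\leq\ell^{i(n-k_i)}$. Passing from $S'$ to $S$ multiplies $I_{\ell^i}$ by at most the square of the index, so $I_{\ell^i}(S)\leq\ell^{i(n-k_i+4)}$. We take the last listed $i$ with $k_i\geq k_0$ and multiply over $\ell$ to obtain \eqref{eq:image}.
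\end{proof}

\subsection{Heavy matrices}

We fix $\eta=10^{-3}$, a sufficiently small absolute constant $\eta_1>0$, and $\gamma=\eta_1^4/100$. We then let $r_1$ be sufficiently large in terms of $\eta_1$. Here and in sections \ref{sec:theta} and \ref{sec:light} we assume
\begin{equation}\label{eq:mid}
r_1\leq r\leq(2-\eta)d,\qquad\nu=\lfloor r\rfloor,\qquad d\tau\leq\tfrac14\gamma r^2,
\end{equation}
which implies \eqref{eq:tau}. We choose $R$ with $\nu+16\leq R<\nu+24$, so that always $\kappa\geq15$. A matrix $G\in\cG$ is \emph{heavy} if $w(G)>N^{(1/4-\gamma)r^2}$, and \emph{light} otherwise.

\begin{proposition}\label{prop:heavy}
The heavy matrices have total weight $O(N^{(1-\eta_1)d\nu})$. They can be divided into two classes such that, almost surely, no window contains two elements of the same class.
\end{proposition}

\begin{proof}
Put $\varphi(k)=\max(0,k-\kappa)^2/(4k)$. Then $\varphi(k)/k$ is nondecreasing, and
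\begin{equation}\label{eq:phi}
n(\kappa+\varphi(n))\leq\tfrac14(n+\kappa)^2=\tfrac14r^2+O(r),\qquad\kappa+\varphi(n)\geq\tfrac14(n+\kappa)\geq\tfrac14r.
\end{equation}
To each pair $(\ell,k)$ of proposition \ref{prop:local} attach $x=\frac12(k-4)\log_N\ell$. By \eqref{eq:S} and \eqref{eq:local}, we have $\sum x\leq n-\delta+o(1)$ as $N\to\infty$, and
\begin{align}
\log_Nw(G)&\leq(n-\delta)\kappa+\sum x\varphi(k)+O(r)\nonumber\\
&\leq\tfrac14r^2+O(r)-\Big[\delta\kappa+\Big(n-\sum x\Big)\varphi(n)+\sum x\big(\varphi(n)-\varphi(k)\big)\Big].\label{eq:bracket}
\end{align}
If $G$ is heavy, the bracket is at most $2\gamma r^2$. By \eqref{eq:phi} this forces $\delta\leq9\gamma r$, so heavy matrices have $\preceq N^{9\gamma dr}$ row spaces. Let $\cH_1$ consist of the heavy matrices of rank at most $n_1=\lfloor(1+\eta_1)r/2\rfloor$, and $\cH_2$ of the others.

Since $n_1\leq(1-\eta/3)d$, choosing $\Lambda$ and then the rows of $K$ gives
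\[
w(\cH_1)\preceq N^{9\gamma dr+(1-\eta/3)d\nu},
\]
which is acceptable. By \eqref{eq:rho}, the exponent in lemma \ref{lem:pairs} for $\cH_1$ is at most
\[
-\big(dr-\tfrac34r^2+\max(0,r-d)^2\big)+O(\eta_1dr).
\]
The expression in parentheses is at least $dr/4$ if $r\leq d$, and equals $(d-r/2)^2\geq\eta^2dr/8$ if $r\geq d$. The exponent is thus negative, which settles $\cH_1$.

For $G\in\cH_2$ we have $n-\kappa\geq\eta_1r/2$, and hence $\varphi(n)\geq\eta_1^2r/16$. Put $k_0=(1-\eta_1)n$ and $x_0=\sum_{k\geq k_0}x$. For $k<k_0$ we have $\varphi(n)-\varphi(k)\geq\eta_1\varphi(n)$, so the bracket in \eqref{eq:bracket} is at least $\eta_1\varphi(n)(n-x_0)-o(1)$. Therefore
\[
n-x_0\leq33\gamma\eta_1^{-3}r\leq\eta_1n.
\]
The integer $c$ in \eqref{eq:image} satisfies $\frac12(k_0-4)\log_Nc\leq x_0\leq\frac12n\log_Nc$, and it follows that
\[
N^{2-2\eta_1}\leq c\leq N^3,\qquad I_c(S)\leq c^{2\eta_1n}.
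\]
We choose in turn $\Lambda$, $c$, the residue of $S$ modulo $c$, and one of $O(N^{2\eta_1})$ lifts of each entry. By \eqref{eq:residues} and $n^2\leq dr$, this gives $\#\cH_2\leq N^{O(\eta_1dr)}$. Now \eqref{eq:bracket} yields $w(\cH_2)\leq N^{dr/2+O(\eta_1dr)}$. By \eqref{eq:prob} and \eqref{eq:rho}, two elements of $\cH_2$ share a window only on a set of measure $O((\#\cH_2)^2/T)=O(N^{-1})$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We begin with two lemmas on the light matrices, still assuming \eqref{eq:mid}. Let $\mu(G)=N^{-d\nu}w(G)$ if $G$ is light and $\mu(G)=0$ otherwise, so that $\mu$ has total mass $O(1)$. We put $q=N^\rho$ and
\begin{equation}
F(h)=\sum_G\mu(G)\,\e\big(hN^{-2}\langle Q,G\rangle\big),\qquad h\in\Z.
\end{equation}
As $\rho-d\nu=d\tau-\sigma$, the definition of a light matrix gives
\begin{equation}\label{eq:atoms}
q\max\mu\leq N^{-\gamma r^2/2}.
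\end{equation}

\subsection{Theta sums and linear relations}\label{sec:theta}

The first lemma is a Borel--Cantelli argument for theta sums in $d$ variables, of the kind used by Marklof and Welsh \cite{MW}. They obtain the tail exponent $2d+4$ from a height function on the Jacobi group. Since we can afford small powers of $N$, we take the corresponding moment from lemma \ref{lem:energy}.

\begin{lemma}\label{lem:theta}
Almost surely, $F(h)\ll N^{-\eta_1d\nu}$ for all $N<|h|\leq q$.
\end{lemma}

\begin{proof}
Let $\theta(X,\bm x)=\sum\e(\bm yX\tp{\bm y}+\bm y\tp{\bm x})$, summed over $\bm y\in\Z^d\cap[-2\nu N,2\nu N]^d$. By proposition \ref{prop:heavy},
\[
F(h)=N^{-d\nu}\prod_{j=1}^\nu\theta(hA_jN^{-2}Q,0)+O(N^{-\eta_1d\nu}).
\]
As $\theta$ is a trigonometric polynomial of degree $O(N)$ in $\bm x$, we have
\[
\int_{\T^D}|\theta(X,0)|^{2d+4}\dd X\ll N^d\int_{\T^D}\int_{\T^d}|\theta(X,\bm x)|^{2d+4}\dd\bm x\dd X\preceq N^{d(d+3)},
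\]
by lemma \ref{lem:energy} with both of its parameters equal to $d+1$. The set of $X\in\T^D$ with $|\theta(X,0)|>N^{(1-\eta_1)d}$ thus has measure at most $N^{-2D+O(\eta_1d^2)}$. Pulling this set back to $\cQ$ under $Q\mapsto hA_jN^{-2}Q$ costs a factor $O((1+N^2/|h|)^D)$. Summing over $h$ and $j$, the exceptional set has measure
\[
\ll(N^\rho+N^{D+1})N^{-2D+O(\eta_1d^2)}\ll N^{-1},
\]
because $2D-\rho=\beta\geq\eta^2d^2/4$.
\end{proof}

We now set
\begin{equation}\label{eq:J}
J_0=\lceil24d/(\gamma r)\rceil,\qquad J=2\lceil8/\eta_1\rceil J_0.
\end{equation}
Then $J\leq C_1d/r$, where $C_1$ depends only on $\eta_1$. For $\bm G=(G_1,\dots,G_{2J})\in\cG^{2J}$, let $l(\bm G)$ be the dimension of the space of linear relations among the $G_i$. The second lemma shows that each relation is nearly as unlikely as prescribing one of the matrices outright.

\begin{lemma}\label{lem:relations}
For $0\leq l\leq2J$ we have
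\begin{equation}
\mu^{\otimes2J}\{\bm G:l(\bm G)=l\}\ll\big(N^{\gamma r^2/4}\max\mu\big)^l.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry we may assume that the first $2J-l$ matrices are a basis of the span. Let $z$ be the largest number of nonzero coefficients in a linear combination of them that has rank at most $\nu$. Given the basis, each of the other $l$ matrices lies in one of boundedly many subspaces of dimension $z$, and so takes $O(N^{2z})$ values. These $l$ matrices therefore contribute $O((N^{2z}\max\mu)^l)$, which suffices when $z\leq\gamma r^2/8$.

For larger $z$ it is enough to show that the bases in question have mass $O(N^{-4Jz})$. Since $\gamma r^2/8<z\leq2C_1d/r$ and $r\geq r_1$, we now have $\nu\leq d/100$ and $20\leq z\leq d$. Stack the $z$ matrices $K_i$ involved to form a $z\nu\times d$ matrix $\bm K$. It lies in the constructible set
\[
Y=\Big\{\bm K\in\mathbb C^{z\nu\times d}:\operatorname{rank}\sum_{i=1}^zt_i\tp K_iAK_i\leq\nu\text{ for some }\bm t\in(\mathbb C^\times)^z\Big\}.
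\]
This set does not depend on $N$, so it has $O(N^{\dim Y})$ integer points of size $O(N)$. It remains to check that $\operatorname{codim}Y\geq4Jz$.

Fix $\bm t$ and a subspace $U$ of dimension $d'=d-\nu$ in the kernel of the sum. These choices account for at most $z+\nu d\leq2\nu d$ parameters. The image $\bm KU$ is totally isotropic for the nondegenerate form $\bigoplus t_iA$, so its dimension $k$ is at most $z\nu/2$. The totally isotropic $k$-planes form a variety of dimension $k(z\nu-k)-\frac12k(k+1)$. The condition on the restriction of $\bm K$ to $U$ therefore has codimension
\[
(z\nu-k)(d'-k)+\tfrac12k(k+1)\geq\min\big(\tfrac14z\nu d',\tfrac18d'^2\big),
\]
as one sees by comparing $k$ with $d'/2$. Subtracting $2\nu d$ gives
\[
\operatorname{codim}Y\geq\min\big(\tfrac1{10}z\nu d,\tfrac1{12}d^2\big).
\]
This is at least $4Jz$, since $z\leq2J$, $J\leq C_1d/r$ and $r\geq r_1$.
\end{proof}

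\subsection{Light matrices}\label{sec:light}

\begin{proposition}\label{prop:light}
Under \eqref{eq:mid}, almost surely $\mu(W)\ll q^{-1}$ for every window $W$.
\end{proposition}

\begin{proof}
Let $W$ be centered at $b=N^2y$, and let $\psi$ be as in the proof of proposition \ref{prop:criterion}. By Poisson summation,
\begin{equation}\label{eq:poisson}
\mu(W)\leq\sum_G\mu(G)\sum_{m\in\Z}\psi\big(q(N^{-2}\langle Q,G\rangle-y+m)\big)=\frac1q\sum_h\hat\psi(h/q)F(h)\e(-hy).
\end{equation}
Fix an even $\chi\in C_c^\infty(\R)$, with values in $[0,1]$ and equal to $1$ on $[-1,1]$, and split the sum using $\chi(h/N)$.

For the low frequencies we use
\[
\sum_h\hat\psi(h/q)\chi(h/N)\e(hx)\ll N(1+N\|x\|)^{-2},
\]
where $\|x\|$ is the distance to $\Z$. The map $K\mapsto\langle Q,\tp KAK\rangle$ is a positive definite quadratic form in $d\nu$ variables, with gradient $O(N)$ on $\cK$. Comparing with the volume of an ellipsoidal shell shows that $O(N^{d\nu-1})$ elements of $\cK$ have values in any interval of length $N$. So the $G$ for which $N^{-2}\langle Q,G\rangle$ lies in a given arc of length $1/N$ modulo $1$ have $\mu$-mass $O(1/N)$. The low frequencies thus contribute $O(1/q)$ to \eqref{eq:poisson}.

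It remains to show that the real trigonometric polynomial
\[
P(y)=\sum_{N<|h|\leq q}f(h)\e(-hy),\qquad f(h)=\hat\psi(h/q)(1-\chi(h/N))F(h),
\]
is bounded. Since its degree is at most $q$ and $J$ is even,
\begin{equation}\label{eq:moment}
\sup|P|^J\ll q\int_0^1P(y)^J\dd y=q\sum_{h_1+\dots+h_J=0}f(h_1)\cdots f(h_J).
\end{equation}

For $\bm G\in\cG^{2J}$ define
\[
\mathcal R(\bm G)=\Big\{\bm h\in\Z^{2J}:|h_i|\leq q,\ \Big|\sum h_iG_i\Big|\leq N^3\Big\}.
\]
If $l(\bm G)=l$, we can select $2J-l$ matrix positions and $2J-l$ indices $i$ for which the corresponding entries of the $G_i$ form a nonsingular square matrix. An element of $\mathcal R(\bm G)$ is determined by its other $l$ coordinates and by the entries of $\sum h_iG_i$ in the selected positions. Hence
\begin{equation}\label{eq:R}
\#\mathcal R(\bm G)\ll q^lN^{6J}.
\end{equation}
This determination uses at most $4J^2$ entries of the $G_i$, each of size $O(N^2)$. The union of all $\mathcal R(\bm G)$ with $l(\bm G)<J_0$ therefore has $O(q^{J_0}N^{14J^2})$ elements. Let $\mathcal S\subset\Z^J$ be the projection of this union to the first $J$ coordinates, and note that $\mathcal S$ does not depend on $Q$. We write the sum in \eqref{eq:moment} as $\Sigma_1+\Sigma_2$, where $\Sigma_1$ contains the terms indexed by $\mathcal S$.

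For $\Sigma_1$ we use lemma \ref{lem:theta}. We have $q\leq N^{dr}$, $\nu\geq r/2$, $\eta_1J\geq16J_0$, and $14J\leq\eta_1dr/4$ as $r\geq r_1$. So almost surely
\[
\Sigma_1\ll N^{drJ_0+14J^2-\eta_1drJ/2}\leq N^{-3drJ_0}\leq q^{-1}.
\]

For $\Sigma_2$, let $\Phi\geq0$ be a smooth compactly supported function on symmetric matrices with $\Phi\geq1$ on $\cQ$. Expanding $\int|\Sigma_2|^2\Phi\dd Q$ gives a sum over $\bm h',\bm h''\notin\mathcal S$ and $\bm G\in\cG^{2J}$ of terms
\[
O\big(\mu^{\otimes2J}(\bm G)\big)\int\Phi(Q)\,\e\Big(N^{-2}\Big\langle Q,\sum_{i=1}^{2J}h_iG_i\Big\rangle\Big)\dd Q,\qquad\bm h=(\bm h',-\bm h'').
\]
The integral decays faster than any power of $N$ unless $\bm h\in\mathcal R(\bm G)$. In that case $\bm h'\notin\mathcal S$ forces $l(\bm G)\geq J_0$. By \eqref{eq:R}, lemma \ref{lem:relations} and \eqref{eq:atoms},
\[
\int_\cQ|\Sigma_2|^2\dd Q\ll N^{6J}\sum_{l\geq J_0}N^{-\gamma r^2l/4}\ll N^{-\gamma r^2J_0/8}\leq N^{-3dr}.
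\]
Chebyshev's inequality shows that $|\Sigma_2|\leq q^{-1}$ outside a set of measure $O(N^{-dr})$. Hence \eqref{eq:moment} is almost surely $O(1)$.
\end{proof}

\subsection{Exponents close to $4d+2$}\label{sec:top}

As $r$ approaches $2d$, the saving in lemma \ref{lem:theta} disappears. On the other hand $\beta$ becomes small, so lemma \ref{lem:spacing} gains in strength. The device below of bounding the fullest window by counting tuples is used in \cite{DGGM}; see also \cite{GM}.

\begin{proposition}\label{prop:top}
Suppose that $r\geq r_1$ and $(2-\eta)d\leq r<2d$. Then, for a suitable $\nu$, the hypotheses of proposition \ref{prop:criterion} hold for almost every $Q\in\cQ$.
\end{proposition}

\begin{proof}
As $d$ is large, we can choose $\nu$ with $(2-3\eta)d\leq\nu\leq(2-2\eta)d$ such that $\nu+1$ is an odd square. We take $R=\nu$. Then $\eta d\leq\tau\leq3\eta d$, so \eqref{eq:tau} holds. For every rank $n$ we have $\kappa\geq(1-4\eta)d$ and $n-\kappa\leq4\eta d$. For $G\neq0$, proposition \ref{prop:local} with $k_0=\kappa-1$ provides an integer $c\ll N^3$ with
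\begin{equation}\label{eq:V}
w(G)\preceq V:=(N^n/\Delta)^\kappa c^{3\eta^2d^2},\qquad I_c(S)\leq c^{5\eta d},
\end{equation}
and $c=1$ unless $n\geq0.9d$. We put $0$ in a class by itself, and classify the other matrices by $n$ and the dyadic sizes of $\Delta$ and $c$. For such a class $\cC$, counting first $\Lambda$ and then $S$ or $K$ gives
\begin{equation}\label{eq:trivial}
\#\cC\preceq\Delta^d(N^n/\Delta)^{n+1},\qquad w(\cC)\preceq\Delta^d(N^n/\Delta)^\nu\leq N^{n\nu}.
\end{equation}

We claim that
\begin{equation}\label{eq:claim}
Vw(\cC)^{\tau/\nu}\preceq N^{n(r-n-1)}\Delta^{-d/4}.
\end{equation}
Since $\kappa+\tau=r-n-1$ and $\kappa\geq d/2$, this follows from \eqref{eq:trivial} if $c=1$ or $\Delta\geq N^{d/10}$. Otherwise at least $0.69d$ of the $\lambda_i$ are at most $N^{1/2}$. At least $d^2/5$ of the ranges for $S_{ij}$, $i\leq j$, in \eqref{eq:S} then have length $\gg N\gg c^{1/3}$, and fixing $S$ modulo $c$ saves a factor $c^{1/3}$ in each. Summing over $c$ and using \eqref{eq:residues}, we improve the first bound in \eqref{eq:trivial} by the factor
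\[
c^{1+10\eta d^2-d^2/15}\leq c^{-d^2/20}.
\]
Hence $w(\cC)\preceq V\#\cC\preceq N^{n\nu}c^{-d^2/30}$. As $\tau/\nu\geq\eta/2$, this saving outweighs the power of $c$ in $V$, and \eqref{eq:claim} follows.

Now put $j=d-n$ and $y=2d+1-r\leq2\eta d$. Then
\[
g(j):=n(r-n-1)-d(r-d-1)=j(y-j),\qquad\beta=\max_{0\leq j\leq d}g(j).
\]
By \eqref{eq:claim}, the class satisfies \eqref{eq:B} as soon as
\begin{equation}\label{eq:zeta}
\mathcal N:=\max_W\#(\cC\cap W)\preceq N^\zeta,\qquad\zeta=\beta-g(j)+\tfrac14\delta d.
\end{equation}
If $\zeta\geq\beta$, this holds by lemma \ref{lem:spacing}. We may therefore assume $\frac14\delta d<g(j)$, which implies $1\leq j<y$ and $\delta\leq8\eta j$. Then \eqref{eq:trivial} gives $\#\cC\preceq N^{2D-3dj/2}$.

Let $k=\lceil4d/j\rceil$ and consider a window with $\mathcal N$ elements of $\cC$. If half of them lie in an affine subspace of dimension less than $k$, lemma \ref{lem:spacing} gives $\mathcal N\preceq N^{10\beta/(dj)}$. Otherwise the window contains at least $(\mathcal N/2)^{k+1}$ affinely independent $(k+1)$-tuples from $\cC$. By \eqref{eq:prob} and Markov's inequality, the total number of such tuples lying in some window is almost surely $\preceq(\#\cC)^{k+1}T^{-k}$. In this case
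\[
\mathcal N\preceq\#\cC\cdot T^{-1+1/(k+1)}\preceq N^{\beta+2-3dj/2+(d+1)j/4}\leq N^{\beta-dj}\leq N^\zeta.
\]
Thus \eqref{eq:zeta} holds unless $\zeta<10\beta/(dj)$.

We show that the classes with $\zeta<10\beta/(dj)$ satisfy \eqref{eq:A}. For them $\beta\leq2g(j)\leq4\eta dj$, so $\zeta\leq40\eta$. Consequently $\cC$ has $\preceq\Delta^d\leq N^{160\eta}$ row spaces. Also $y-2j-1=g(j+1)-g(j)\leq40\eta$, whence
\[
\beta\leq g(j)+40\eta\leq(j+1)(j+40\eta).
\]
For $n=d-j$ we have $2n(n+1)-n'(n'+1)=2D-2j^2$, so the exponent in lemma \ref{lem:pairs} is $320\eta+\beta-2j^2$. If $j\geq2$ this is less than $-1$, and $\mathcal N\leq1$ almost surely.

Finally let $j=1$, so that $\beta\leq2+80\eta$. The difference of two elements with the same row space lies in a space of dimension $D-d$. As in lemma \ref{lem:pairs}, such elements share a window only on a set of measure $\preceq N^{160\eta+\beta-2d}$, which we discard. Suppose then that a window contains $G_0,G_1,G_2\in\cC$, with distinct kernels $\R\bm z_0,\R\bm z_1,\R\bm z_2$. These matrices are not collinear, for by semidefiniteness the kernel of the middle one would be contained in the other two kernels. So $X=G_1-G_0$ and $X'=G_2-G_0$ are independent, and they satisfy
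\[
\bm z_0X\tp{\bm z}_1=0,\qquad\bm z_0X'\tp{\bm z}_2=0,\qquad\bm z_1X'\tp{\bm z}_2=\bm z_1X\tp{\bm z}_2.
\]
Given the kernels and $X$, the matrix $X'$ lies in an affine subspace of dimension $D-2$. For $1\leq\varrho\ll N^2$, there are thus $O(N^2\varrho^{D-3})$ choices of $X'$ within distance $\varrho$ of $\R X$. Summing dyadically, and using $|X\wedge X'|\gg1$ at distances less than $1$, we get
\[
\sum_X\sum_{X'}\frac1{|X\wedge X'|}\ll\sum_X\frac{N^{2D-6}}{|X|}\ll N^{4D-10},
\]
since $X$ lies in a hyperplane. By \eqref{eq:prob}, such a triple exists only on a set of measure
\[
\preceq N^{480\eta}T^{-2}N^{4D-10}=N^{480\eta+2\beta-6}\leq N^{-1}.
\]
Hence $\mathcal N\leq2$ almost surely. All exceptional sets above have measure bounded by a negative power of $N$, so the conclusions hold for the $O(\log^2N)$ classes simultaneously.
\end{proof}

\subsection{Proof of theorem \ref{thm:main}}\label{sec:end}

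\begin{proof}[Proof of theorem \ref{thm:main}]
The positive definite matrices are a countable union of compact sets, so it suffices to consider $Q\in\cQ$.

Suppose first that $r=2d$, and take $\nu=2d$ and $\tau=0$. Then $\beta=0$, so by lemma \ref{lem:spacing} the single class $\cG$ satisfies \eqref{eq:A}, and proposition \ref{prop:criterion} gives \eqref{eq:conj}. This case follows the pattern of the $L^6$ estimate in \cite{DGG} and of the decoupling argument for large $p$ in \cite{DGGM}. For $r\geq2d$ we have $\sigma=d(r-d-1)$, so the bound for $r>2d$ follows from that for $r=2d$ and $|u|^2\ll N^d$. This covers all $p\geq4d+2$.

Now let $r<2d$ and assume the second condition in \eqref{eq:range}. If $C$ is large enough, it implies $r\geq r_1$ and $d\{r\}\leq\gamma r^2/4$. If $r\geq(2-\eta)d$, we apply propositions \ref{prop:top} and \ref{prop:criterion}.

Otherwise \eqref{eq:mid} holds. By proposition \ref{prop:heavy}, the two classes of heavy matrices satisfy \eqref{eq:A}. For the class $\cC$ of light matrices, proposition \ref{prop:light} gives
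\[
w(\cC)^{\tau/\nu}\,w(\cC\cap W)\ll N^{d\tau}N^{d\nu-\rho}=N^\sigma,
\]
which is \eqref{eq:B}. Proposition \ref{prop:criterion} now completes the proof.
\end{proof}

\end{document}
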